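# Stable reduction of curves in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Berkovich skeleton, the stable reduction and the conductor exponent of any curve of genus at least 2 over a number field can be computed in polynomial time. The result holds at every prime and allows arbitrary wild ramification. The proof rests on two structural results. The first is that the discs obstructing semistability of a cover of $\mathbb P^1$ have centres of polynomially bounded degree. The second is that Weierstrass points equidistribute in mixed characteristic, with an explicit error term.

## 1. Introduction

Brandt and Helminck [BH] start from the problem of finding the Berkovich skeleton of a curve from its equation. They solve it for $y^n=f(x)$ when the residue characteristic $p$ does not divide $n$, and they propose the wild case for future work. We solve the problem for arbitrary equations over number fields and arbitrary $p$.

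**Previous results.** In principle, stable reduction can be found by adjoining the $\ell$-torsion of the Jacobian and resolving singularities. This torsion has degree $\ell^{2g}$, and the method is regarded as infeasible for $g>2$ [Os]. Explicit methods are known in the following main cases.

- Tame covers of $\mathbb P^1$, where the tree spanned by the branch points suffices [LL, BW, BH, DDMM, He].
- Covers of degree exactly $p$ [LM, GP, Os].
- Plane quartics with non-hyperelliptic reduction [SSW]. That paper, from 2026, leaves open the quartics with hyperelliptic reduction at $p=2$.

For wild conductor exponents there are formulas for covers of degree less than $p$ [Sp], and torsion-based algorithms in small genus [DD]. To my knowledge, no algorithm of polynomial complexity was known for general curves.

**Theorem 1.** *Take as input a number field $K_0$, a prime $\mathfrak p\mid p$, and an absolutely irreducible $F\in K_0[x,y]$ in dense representation. Suppose that the smooth projective model $X$ of $F=0$ has genus $g\ge2$. A Las Vegas algorithm computes the following in expected time polynomial in the bit length of the input:*

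1. *the minimal skeleton of $X$ over $\mathbb C_p$, as an explicit weighted metric graph, and a skeleton of the cover $x:X\to\mathbb P^1$;*
2. *the stable reduction over $\overline{\mathbb F}_p$, given by the function fields of its components and the places glued at each node;*
3. *the conductor exponent of $\operatorname{Jac}X$ at $\mathfrak p$.*

*All of these, and the local $L$-factor at $\mathfrak p$, can be computed deterministically in time polynomial in the input length and $p$.*

A field over which $X$ becomes semistable can have superpolynomial degree, and the algorithm never constructs one. The exponent in the running time is large, and I make no claim of practicality.

The structural results are as follows. Let $K$ be a complete discretely valued field of mixed characteristic with perfect residue field and $v(K^\times)=\mathbb Z$. Let $x:X\to\mathbb P^1_K$ have degree $d\geq2$ and be unramified over $\infty$. Put $\gamma=g+d$. Call an open disc in $\mathbb A^1$ **bad** if its geometric preimage is not a disjoint union of open discs.

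**Theorem 2.** *There are fewer than $\gamma$ disjoint closed discs, called critical, such that an open disc is bad exactly when it contains one of them. Each critical disc has the form $\{v(x-\alpha)\ge r\}$, where $[K(\alpha):K]\le6\gamma^6$ and $r$ has denominator at most $2016\gamma^{13}$.*

These bounds do not depend on $p$, on $K$, or on the equation of $X$.

**Theorem 3.** *Let $X$ be a curve of genus $g\ge1$ over a complete, algebraically closed, nontrivially valued non-Archimedean field of characteristic $0$. As $\deg\mathcal L\to\infty$, the Weierstrass points of line bundles $\mathcal L$ equidistribute towards Zhang's measure on $X^{\rm an}$.*

Amini [Am] proved this for powers of a line bundle in residue characteristic $0$, and expected it in every characteristic. Proposition 4 gives an explicit error term.

The algorithm uses Weierstrass points to approximate the critical discs, and uses Theorem 2 to round the approximations to exact values. It then computes each component and each node over its own small field and assembles the results.

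## 2. Conventions

Except in §3, $K$ is as above, $\pi$ is a uniformizer and $e=v(p)$. Analytic spaces are taken over the completed algebraic closure $C$, with residue field $k$. Write
$$D(a,r)=\{v(x-a)>r\},\qquad D[a,r]=\{v(x-a)\ge r\},$$
and let $\zeta(a,r)$ be their boundary point. Radii of discs are rational.

A type 2 point $\xi$ has a valuation $v_\xi$ and a residue curve $C_\xi$ of genus $g_\xi$. The points of $C_\xi$ are the directions at $\xi$. A *tame parameter* at $\xi$ is a function $t$ with $v_\xi(t)=0$ whose reduction is separating. Put $v_\xi(f\,dt^{\otimes j})=v_\xi(f)$.

A skeleton $\Gamma$ has a retraction $\tau$ and a canonical divisor $K_\Gamma=\sum(2g_\xi-2+\operatorname{val}\xi)\,\xi$ of degree $2g-2$. The Laplacian $\Delta$ has mass at $\xi$ equal to minus the sum of the outgoing slopes. We use three standard facts.

**(F1)** For a nonzero meromorphic $j$-differential $\omega$ with $j\ge0$, one has $\Delta v(\omega)=\tau_*\operatorname{div}\omega-jK_\Gamma$ on $\Gamma$ [BPR; KRZ, §2].

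**(F2)** A finite map $x:X\to\mathbb P^1$ admits arbitrarily large compatible skeleta $x^{-1}(T)\to T$. Each edge maps linearly onto an edge, with expansion factor equal to the local degree $n_\xi$ along it. The local degrees in each fibre sum to $d$ [ABBR].

**(F3)** Let $u\in K(X)$ be nonconstant, and let $R$ be the integral closure of $\mathcal O_K[u]$ in $K(X)$. The irreducible components of $\operatorname{Spec}R/\pi R$ correspond to Galois orbits of points above the Gauss point. Its closed points correspond to Galois orbits of connected components of preimages of residue discs. Incidence corresponds to lying in the boundary [BL].

If $U$ is the preimage of an open disc or annulus, let $\chi(U)$ be the sum of $2-2\,\mathrm{genus}-\#\mathrm{ends}$ over its components. Here the genus counts cycles as well as the $g_\xi$. For a skeleton containing the ends of $U$, we have $\chi(U)=-\deg K_\Gamma|_U$. A component is a disc exactly when it has genus $0$ and one end.

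## 3. Weierstrass points

Here $C$ is any field as in Theorem 3. Let $\mathcal D$ be a divisor of degree $m\ge2g-1$. Put $V=H^0(X,\mathcal O(\mathcal D))$ and $n=\dim V=m-g+1$. Fix a basis of $V$ and form
$$W=\det\big(D_t^{(i)}f_j\big)_{0\le i,j<n}\,dt^{\otimes n(n-1)/2},\qquad D_t^{(i)}=\tfrac1{i!}\partial_t^{\,i}.$$
This differential is independent of $t$. The Weierstrass divisor $\mathcal W=\operatorname{div}W+n\mathcal D$ is effective of degree $gn^2$.

On a skeleton $\Gamma$, Zhang's measure is $\mu/g$, where
$$\mu=\sum_\xi g_\xi\delta_\xi+\sum_{\text{edges }E}\frac{\text{length measure on }E}{\ell_E+R_E}.$$
Here $\ell_E$ is the length of $E$, and $R_E$ is the effective resistance between its endpoints in $\Gamma\setminus E$.

**Proposition 4.** *For every continuous piecewise linear function $\psi$ on $\Gamma$,*
$$\Big|\int\psi\,d\tau_*\mathcal W-nm\int\psi\,d\mu\Big|\le\frac{ng}2\Big(\Big|\int\psi\,dK_\Gamma\Big|+\int_\Gamma|\psi'|\Big)+g\,v(m!)\,\|\Delta\psi\|,$$
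*where $\|\cdot\|$ denotes total variation.*

Step 1 below uses a logarithmic-derivative argument in the style of Dwork and Robba. The use of slopes in Step 2 follows [Am].

*Proof.* At a type 2 point $\xi$, the space $V$ has an orthonormal basis, meaning a basis of valuation $0$ with linearly independent reductions [AB]. Let $w(\xi)$ be the valuation of the determinant expressing the fixed basis in an orthonormal one. Put $\varepsilon(\xi)=v_\xi(W)-w(\xi)$.

*Step 1: $0\le\varepsilon\le g\,v(m!)$.* Take a tame parameter $t$ and an orthonormal basis $(f_j)$, so that $\varepsilon(\xi)=v_\xi\det(D_t^{(i)}f_j)$. The function $t$ is an étale coordinate at the generic point of $C_\xi$ in a semistable model. Hence the $D_t^{(i)}$ preserve integrality and reduce to Hasse derivatives. This gives $\varepsilon\ge0$.

Let $0=o_0<\dots<o_{n-1}$ be the vanishing orders of the reduction of $V$ at a general point of $C_\xi$. A ratio of two elements of $V$ has degree at most $m$, and so does its reduction. Thus $o_{n-1}\le m$, and therefore $o_i\le i+g$. Evaluating at that point shows that $v_\xi\det(D_t^{(o_i)}f_j)=0$.

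The monic differential operator of order $n$ annihilating $V$ is a product of operators $\partial_t-(\partial_th)/h$. Its coefficients are integral because $v_\xi(\partial_th)\ge v_\xi(h)$. Dividing by this operator shows that, on $V$, every $\partial_t^{\,o}$ is an integral combination of $1,\partial_t,\dots,\partial_t^{\,n-1}$. Consequently
$$v_\xi\det(\partial_t^{\,o_i}f_j)\ge v_\xi\det(\partial_t^{\,i}f_j).$$
It follows that $\varepsilon(\xi)\le\sum_i\big(v((i+g)!)-v(i!)\big)\le g\,v(m!)$.

*Step 2: the slopes of $w$.* Fix $\xi\in\Gamma$ and a direction $\nu$ of $\Gamma$ at $\xi$. There is a basis of $V$, orthogonal at $\xi$, for which the slopes $\partial_\nu v(f_j)$ are distinct. At a type 2 point, lift a basis with distinct orders at $\nu$. At a type 3 point, apply Gaussian elimination to Laurent expansions.

Such a basis remains orthogonal on a short segment in direction $\nu$. So $w$ extends to a continuous piecewise linear function on $\Gamma$, and $\partial_\nu w$ is the sum of these $n$ distinct integers.

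For $a\in\Gamma$, choose $j_a$ with $\Delta j_a=\delta_a-\delta_\xi$, and put $i_\nu(a)=\partial_\nu j_a(\xi)$. This is the current through $\nu$ in a unit flow from $\xi$ to $a$, so it lies in $[0,1]$. Extend $i_\nu$ linearly to divisors. For $0\ne f\in V$, (F1) gives
$$\partial_\nu v(f)=i_\nu\big(\tau_*(\operatorname{div}f+\mathcal D)\big)-i_\nu(\tau_*\mathcal D)\in[0,m]-i_\nu(\tau_*\mathcal D).$$
The sum of $n$ distinct integers in an interval of length $m=n-1+g$ differs from $n$ times the midpoint by at most $ng/2$.

The effective resistance function $\rho$ satisfies $\partial_\nu\rho(\cdot,a)=1-2i_\nu(a)$. Therefore all slopes of
$$\lambda=w-\tfrac n2\,\rho(\cdot,\tau_*\mathcal D)$$
have absolute value at most $ng/2$.

*Step 3.* The Chinburg–Rumely formula [CR] says that $\frac12\Delta\rho(\cdot,a)=\mu-\frac12K_\Gamma-\delta_a$. Applying (F1) to $W$ gives
$$\tau_*\mathcal W=n\tau_*\mathcal D+\tbinom n2K_\Gamma+\Delta(w+\varepsilon)=nm\,\mu-\tfrac{ng}2K_\Gamma+\Delta\lambda+\Delta\varepsilon.$$
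Integrate $\psi$, using $\int\psi\,\Delta\lambda=\int\psi'\lambda'$ and $\int\psi\,\Delta\varepsilon=\int\varepsilon\,\Delta\psi$. ∎

*Proof of Theorem 3.* Since $v(m!)=O(m)$, the error divided by $gn^2$ is $O(1/n)$. As $\Gamma$ and $\psi$ vary, the functions $\psi\circ\tau$ are dense in the continuous functions on $X^{\rm an}$. ∎

## 4. Bad discs and the different

Return to the setting of Theorem 2. Let $Z\subset X^{\rm an}$ consist of the points that have positive genus, lie on an embedded circle, or lie on an arc joining two distinct poles of $x$.

**Lemma 5.** *An open disc is bad exactly when it meets $x(Z)$. If $U_1,U_2,\dots$ are the preimages of disjoint open discs, then*
$$\sum_i\big(\#\mathrm{ends}(U_i)-\chi(U_i)\big)\le2\gamma-2.$$

*Proof.* An open disc in $X$ containing no pole misses $Z$. Conversely, let $U$ be a component of the preimage of $D$ that is not a disc. If $U$ has positive genus, it meets $Z$. Otherwise join two of its ends inside $U$, and continue both along lifts of the ray from the boundary of $D$ to $\infty$. This produces a circle, or an arc between distinct poles, passing through $U$.

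For the inequality, the complement of $\bigcup U_i$ has at most $d$ components. It therefore contributes at least $\sum\#\mathrm{ends}(U_i)-2d$ to $\deg K_\Gamma=2g-2$. The $U_i$ contribute $-\sum\chi(U_i)$. ∎

By (F2), the rays from $x(Z)$ to $\infty$ form a finite tree whose leaves other than $\infty$ have type 2. Define the **critical discs** to be the closed discs corresponding to these leaves. An open disc is bad exactly when it contains one. Each bad disc contributes at least $2$ in Lemma 5, so there are fewer than $\gamma$ critical discs.

Call $r\in\mathbb Q$ a **jump** of $a$ if some $\xi$ above $\zeta(a,r)$ satisfies $2g_\xi-2+t_\xi>0$. Here $t_\xi\geq2$ counts the directions at $\xi$ lying over the directions of $a$ and $\infty$.

If $D[\alpha,r]$ is critical, then $r$ is a jump of $\alpha$. Indeed, no open disc inside it is bad. Without a jump, every point above $\zeta(\alpha,r)$ would have genus $0$ and one direction over $\infty$. A slightly larger open disc would then not be bad either.

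**Lemma 6.** *Let $A\subset\overline K$ be a finite set containing the branch points and a point of each critical disc. Let $T$ be the tree spanned by $A\cup\{\infty\}$. Let $S\subset T$ be a finite set of type 2 points containing all points of valence at least $3$, and all $\zeta(a,r)$ with $a\in A$ and $r$ a jump of $a$. Then $x^{-1}(S)$ is a semistable vertex set of $X$.*

*Proof.* Open discs disjoint from $T$ are not bad. Above an open edge of $T\setminus S$, every point has genus $0$ and exactly two directions lying over the edge. So the preimage of the edge is a union of intervals, to which only discs are attached. The components of the complement of $x^{-1}(S)$ are therefore discs and annuli. ∎

Following the approach of [CTT], we use the different. For $\zeta=\zeta(a,r)$, put
$$\mathfrak d(\zeta)=\sum_{\xi\mapsto\zeta}n_\xi\big(v_\xi(dx)-r\big),\qquad c=ed^2.$$

**Lemma 7.** *We have $0\le\mathfrak d\le c$. The function $r\mapsto\mathfrak d(\zeta(a,r))$ is continuous and piecewise linear, with right derivative*
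$$\chi(U)+\operatorname{ram}(U)-d.\tag{1}$$
*Here $U=x^{-1}D(a,r)$, and $\operatorname{ram}(U)$ is the degree of the ramification divisor on $U$.*

*If $D(a,r)$ contains no branch point except possibly $a$, then every component of $x^{-1}D(a,r+c+1)$ is a disc containing exactly one point above $a$.*

*Proof.* Rescale $x-a$ to have valuation $0$ at $\xi$, and expand it as $\sum c_jt^j$ on a general residue disc. The $c_j$ are integral, and some $c_j$ with $1\le j\le d$ is a unit. Hence $v_\xi(dx)-r=\min_{j\ge1} v(jc_j)$ lies in $[0,ed]$.

By (F1), the inward slopes of $v(dx)$ at the ends of $U$ sum to $\operatorname{ram}(U)+\chi(U)$. Together with (F2), this gives (1).

Under the last hypothesis, (1) equals $\chi(U)-\#x^{-1}(a)$. This is a nonpositive integer, and it vanishes exactly when $U$ has the asserted form. Since $0\le\mathfrak d\le c$, it vanishes at some radius in $[r,r+c+1]$. The asserted form persists for smaller discs. ∎

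## 5. Polynomial bounds

We first prove an integrality property of $\mathfrak d$, in the spirit of the Hasse–Arf theorem. It comes from a multiplicity bound of Artin–Winters type.

**Lemma 8.** *Let $\xi$ be a type 2 point. Suppose that three points of $X(K)$ lie in three different components of $X^{\rm an}\setminus\{\xi\}$. Then $v_\xi(K(X)^\times)=\frac1m\mathbb Z$ with $m\le2g+1$.*

*Proof.* At most one point separates three given points pairwise, so $\xi$ is Galois-fixed. We may pass to the completed maximal unramified extension of $K$. Choose a regular model with strict normal crossings in which $\xi$ is a component. Then $m$ is the multiplicity of this component. Attach one leg to the dual graph for each of the three points. The vertex $\xi$ separates the three legs. Adjunction gives
$$2g+1=\sum_E m_E\,(2g_E-2+\operatorname{val}E),$$
where the valence includes legs.

Negative terms come only from rational components of valence $1$. Each is the end of a *tail*: a chain of rational curves attached to a component $E$ with $g_E>0$ or $\operatorname{val}E\ge3$. Repeatedly contract $(-1)$-curves in tails. This preserves normal crossings and does not contract $\xi$. Afterwards all self-intersections in tails are at most $-2$, so the end of a tail attached to $E$ has multiplicity at most $m_E/2$.

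Thus a component $E$ with $t$ tails contributes, together with its tails, at least
$$m_E\,(2g_E-2+\operatorname{val}E-t/2).$$
This is nonnegative because $t\le\operatorname{val}E-1$. For $E=\xi$ we have $t\le\operatorname{val}E-3$, so the contribution is at least $m$. ∎

Put $B=(2g+1)d^3\le2\gamma^4$ and $\Lambda=\operatorname{lcm}(1,\dots,B)$. The $p$-part of $\Lambda$ is at most $B$.

**Lemma 9.** *Let $\beta\in\overline K$. Suppose that $D(\beta,r)$ is not bad and contains no branch point, and that its preimage has $s$ components. Then*
$$\mathfrak d(\zeta(\beta,r))+(d-s)\,r\in\Lambda^{-1}v(K(\beta)^\times).$$

*Proof.* For $r'\ge r$, let $s(r')$ be the number of components above $D(\beta,r')$. All of them are discs. For large $r'$ the cover splits and $\mathfrak d$ vanishes. So (1) gives
$$\mathfrak d(\zeta(\beta,r))=\int_r^\infty\big(d-s(r')\big)\,dr'=\sum_{i=1}^{d-s}(\rho_i-r),$$
where the $\rho_i>r$ are the radii at which $s(r')$ increases, counted with multiplicity.

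For each $i$, there are two points $Q,Q'$ above $\beta$, in the same disc, whose paths to the boundary of that disc merge at a point $\xi$ above $\zeta(\beta,\rho_i)$. The point $\xi$ separates $Q$, $Q'$ and any pole of $x$. These three points are defined over an extension of $K(\beta)$ of degree at most $d^3$. Lemma 8 now shows that $\rho_i=v_\xi(x-\beta)$ has denominator at most $B$ relative to $v(K(\beta)^\times)$. ∎

**Proposition 10.** *Every critical disc contains a point of degree at most $6\gamma^6$ over $K$.*

*Proof.* There are at most $2\gamma$ branch points, so we may assume that the critical disc $D_0$ contains none. Its stabilizer field $K_1$ has degree less than $\gamma$. Let $L$ be the completed maximal unramified extension of $K_1$, and renormalize so that $v(L^\times)=\mathbb Z$.

Choose $\alpha\in D_0$ of minimal degree $N$ over $L$, with minimal polynomial $f$. Write $D_0=D[\alpha,r_0]$. All roots of $f$ lie in $D_0$.

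*The degree $N$ is a power of $p$.* This is an argument of Ax. Let $p^a$ be the $p$-part of $N$. The Hasse derivative $D^{(N-p^a)}f$ has degree $p^a$ and unit leading coefficient $\binom N{p^a}$. Rescaling $D_0$ to the unit disc shows that its roots lie in $D_0$. By minimality, $N=p^a$.

*An affine function with nonzero slope.* The values $v(\alpha-\beta)$ with $[L(\beta):L]<N$ have bounded denominators and are less than $r_0$. Using (F2), we can therefore choose $J=(r_1,r_0)$ such that:

- $D[\alpha,r_1]$ contains no branch point and no point of degree less than $N$;
- the preimage of $\{v(x-\alpha)\in J\}$ is a union of $t$ annuli.

Let $s\ge t$ be the sum of the prime-to-$p$ parts of the degrees of these annuli. If $v(\beta-\alpha)=r\in J$, the preimage of $D(\beta,r)$ consists of $s$ discs. By (1), the function
$$\phi(r)=\mathfrak d(\zeta(\alpha,r))+(d-s)r$$
is affine on $J$ with slope $\sigma=\chi(U)-s$, where $U=x^{-1}D(\alpha,r)$. This disc is bad, so $\chi(U)<t\le s$ and $\sigma\ne0$. Lemma 5 gives $|\sigma|\le3\gamma$.

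*Test points.* The extension $L(\alpha)/L$ is totally ramified. So for every integer $j$ there is $h_j\in L[x]$ of degree less than $N$ with $v(h_j(\alpha))=j/N$. This polynomial has no zero in $D[\alpha,r_1]$, so its valuation is constant there.

Let $q$ be a large prime, and suppose that $r=j/(qN^2)\in J$ with $q\nmid j$. At $\zeta(\alpha,r)$, both $f^q$ and $h_j$ have valuation $j/N$. After scaling, $f^q-h_j$ reduces there to $u^{qN}$ minus a nonzero constant. It therefore has a root $\beta$ with $v(\beta-\alpha)=r$.

The field $L(\beta)$ has degree at most $qN$. Its value group contains $v(h_1(\beta))=1/N$ and $v(f(\beta))=j/(qN)$, so it equals $\frac1{qN}\mathbb Z$. Lemma 9 gives
$$\phi\big(j/(qN^2)\big)\in\tfrac1{\Lambda qN}\mathbb Z.$$
Subtracting this relation for two consecutive values of $j$ gives $N\mid\sigma\Lambda$. Since $N$ is a power of $p$, we obtain $N\le|\sigma|B\le6\gamma^5$.

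*Descent.* A monic polynomial of degree $N$ has all its roots in $D_0$ exactly when its valuation at $\zeta(\alpha,r_0)$ is at least $Nr_0$. Approximate $f$ by such a polynomial $f_2$ over a finite unramified Galois extension $K_2/K_1$. Choose $\theta\in\mathcal O_{K_2}$ of trace $1$. Then $\operatorname{Tr}(\theta f_2)\in K_1[x]$ is monic and satisfies the same inequality. Any root of it has degree at most $\gamma N$ over $K$. ∎

**Proposition 11.** *Every jump of $a\in\overline K$ has denominator at most $336\gamma^7[K(a):K]$.*

*Proof.* Replace $K$ by the completed maximal unramified extension of $K(a)$, renormalize, and translate $a$ to $0$. Let $r_0$ be a jump. If $r_0=v(b)$ for a branch point $b$, its denominator is at most $2\gamma$. Assume that this is not the case.

*The $p$-part.* On the two sides of $r_0$, write $\mathfrak d(\zeta(0,r))=a_\pm+s_\pm r$ with $s_\pm\in\mathbb Z$. By (1), $s_+-s_-=-\chi(U)$, where $U$ is the preimage of a thin annulus around radius $r_0$. Every component of $U$ has at least two ends, and one has positive genus or at least three ends. Hence $0<s_+-s_-\le2\gamma$.

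Apply Lemma 9 with $r=j/q$ close to but different from $r_0$, and with $\beta^q=\pi^j$. It gives $a_\pm\in\frac1{\Lambda q}\mathbb Z$ for every large prime $q$, so $a_\pm\in\frac1\Lambda\mathbb Z$. Since $r_0=(a_--a_+)/(s_+-s_-)$, the $p$-part of its denominator is at most $2\gamma B\le4\gamma^5$.

*The prime-to-$p$ part.* Call this part $M$. Some element of inertia acts on the residue line at $\zeta(0,r_0)$ by multiplication by a primitive $M$-th root of unity. A power of it, with exponent at most $d$, fixes a point $\xi$ witnessing the jump.

We obtain an automorphism of $C_\xi$ of finite order that preserves the $t_\xi$ marked points. Its prime-to-$p$ part has order at least $M/d$. The tame Hurwitz bound gives
$$M/d\le42(2g_\xi-2+t_\xi)\le84\gamma.$$
Multiplying the two bounds proves the proposition. ∎

Lemma 5 and Propositions 10 and 11 prove Theorem 2.

## 6. Finding the critical discs

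From now on $K=(K_0)_{\mathfrak p}$ and $\pi\in K_0$. After a Möbius transformation, $x$ is unramified over $\infty$. "Polynomial" means polynomial in the input length.

We use the following standard polynomial-time operations.

- Linear algebra, and factoring over number fields and local fields [Le, Ch, CG].
- Computation of primes, valuations and $p$-maximal orders [BuL].
- Computation of Puiseux expansions and Riemann–Roch spaces [Ch, HI].
- Decomposition of finite algebras over $\mathbb F_q(u)$, and computation of places and genera of function fields [IRS, Hs].

Randomness is needed only to factor polynomials over finite fields and to construct irreducible ones. Both tasks have deterministic algorithms with an extra factor polynomial in $p$.

Every number field in §§6–7 arises from $K_0$ by adjoining a *bounded* number of algebraic numbers of polynomial degree and logarithmic height. So all sizes remain polynomial.

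**Proposition 12.** *One can compute in polynomial time a nonzero $\Theta\in K_0[x]$ that vanishes at every branch point and has a root in every critical disc.*

*Proof.* *Step 1: a range for the radii.* Compute an integer $h\ge0$ such that $v(b)\ge-h$ and $v(b-b')\le h$ for all distinct branch points $b,b'$. Resultant bounds show that $h$ is polynomially bounded. Put $H=h+2c+3$.

Lemma 7, applied to $1/x$, shows that the cover splits over the disc $E=\{v(x)<1-H\}$ around $\infty$. So the critical discs lie in $D[0,1-H]$.

No disc $D(a,H-1)$ is bad. To see this, apply Lemma 7 at a branch point of $D(a,h+c+1)$ if there is one, and at $a$ otherwise. Hence every critical radius lies in $[1-H,H-1]$.

*Step 2: doubling.* Let $X'$ be the pullback of $X$ along $x=z+\pi^Hz^2$. It is a double cover of $X$ ramified at the poles of $x$. So it is geometrically connected, and its genus $g'$ is at most $2\gamma$.

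The preimage of $D(0,-H)$ in the $z$-line consists of two discs with common boundary point $\zeta(0,-H)$. Each maps isomorphically onto $D(0,-H)$. Thus $X'$ contains two copies of $x^{-1}D(0,-H)$.

Consider an arc between two poles of $x$. Since $X$ splits over $E$, the two copies of its part over $D(0,-H)$ have the same endpoints in $X'$. Together they form a circle.

The part of $Z$ over $D(0,-H)$ lies above fewer than $\gamma$ segments of length at most $2H$. Its length is therefore at most $2d\gamma H$. It follows that, above the boundary point of each critical disc, the first copy contains a point $\xi'$ that has positive genus or lies on a circle of length at most $\ell=4d\gamma H$.

*Step 3: approximation.* Put
$$M_1=6\gamma^6,\qquad M_2=2016\gamma^{13},\qquad\eta=1/(M_1^2M_2).$$
Let $\mathcal D$ be the least multiple of the polar divisor of $z$ on $X'$ with $n>96\gamma^5eH\eta^{-2}$. We claim that, for every critical disc $D[\alpha,r_0]$, some Weierstrass point $Q$ of $\mathcal D$ satisfies $x(Q)\in D(\alpha,r_0-\eta)$.

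In the first disc of the $z$-line, let $I$ be the copy of the segment from $\zeta(\alpha,r_0-\eta)$ to $\zeta(\alpha,r_0)$. Take the continuous function that increases linearly from $0$ to $\eta$ along $I$ and is locally constant off $I$. Let $\psi$ be its pullback to $X'$.

Use the smallest skeleton $\Gamma$ containing $z^{-1}(I)$. Its leaves of genus $0$ lie over the endpoints of $I$, so there are at most $2d$ of them. Hence
$$\Big|\int\psi\,dK_\Gamma\Big|\le2g'+2d,\qquad\int|\psi'|\le d,\qquad\|\Delta\psi\|\le2d.$$
The error in Proposition 4, divided by $nm$, is thus at most $12\gamma^2e/n$.

The function $\psi$ is nonnegative and $d$-Lipschitz, and $\psi(\xi')=\eta$. On a circle of length $\ell'$, the density of $\mu$ is at least $1/\ell'$. In both cases of Step 2, therefore,
$$\int\psi\,d\mu\ge\frac{\eta^2}{2d\ell}>\frac{12\gamma^2e}{n}.$$
So $\psi$ is positive at some Weierstrass point, which proves the claim.

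Compute the Wronskian determinant with respect to $z$, and take its norm to $K_0(z)$. Let $A_0$ consist of the $x$-values of the finite zeros of this norm, together with the branch points of $x$. On an unramified finite fibre the determinant is regular, so its zeros are not cancelled in the norm. Therefore $A_0$ meets every $D(\alpha,r_0-\eta)$.

*Step 4: rounding.* Run through all $a\in A_0$, up to conjugacy over $K$, and all $r\in[-H,H]$ of denominator at most $M_2$. For each pair, we find a nonzero $f\in K_0[x]$ of degree at most $M_1$ with a root in $D(a,r-\eta)$, if one exists.

By Newton polygons, the condition on $f$ is
$$v(f(a))>\nu(f),\qquad\text{where }\ \nu(f)=\min_i\big(v(D^{(i)}f(a))+i(r-\eta)\big).$$
After scaling $f$, we may assume that $\nu(f)=b\in[0,1)$. There are polynomially many possible values $b$. For each, test whether the lattice $\{\nu(f)\ge b,\ v(f(a))>b\}$ is contained in the lattice $\{\nu(f)>b\}$. If it is not, one of its basis vectors is a solution. This is linear algebra over the localization of $\mathcal O_{K_0}$ at $\mathfrak p$.

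Suppose that $D[\alpha,r_0]$ is critical, $a\in D(\alpha,r_0-\eta)$ and $r=r_0$. By Theorem 2, this value of $r$ is tried, and we may take $[K(\alpha):K]\le M_1$. Approximating the minimal polynomial of $\alpha$ shows that a solution $f$ exists.

Any solution has a root $\alpha'$ with $v(\alpha'-\alpha)>r_0-\eta$. The number $v(\alpha'-\alpha)$ is infinite or has denominator at most $M_1^2$. By the choice of $\eta$, it is at least $r_0$.

Take $\Theta$ to be the product of the branch polynomial and all the polynomials $f$ found. ∎

## 7. Components and nodes

**Lemma 13.** *Let $K'$ be a completion of a finite extension of $K_0$ at a prime above $\mathfrak p$, with uniformizer $\pi'$ and residue field $k'$. Suppose that $X(K')\ne\emptyset$. Let $u$ be a given nonconstant function, and let $R$ be the integral closure of $\mathcal O_{K'}[u]$ in $K'(X)$. In time polynomial in the size of these data, one can compute a $k'[u]$-basis of $R/\pi'R$, lifts of this basis to $R$, and its multiplication table.*

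*Proof.* Let $\mathcal X$ be the normalization of $\mathbb P^1_{\mathcal O_{K'}}$ in $K'(X)$. The group $H^1(\mathcal X,\mathcal O)$ injects into the corresponding group of a desingularization. The latter is torsion-free, because a regular model with a section is cohomologically flat [Ra, Theorem 7.2.1].

So the vector bundle $u_*\mathcal O_{\mathcal X}$ has $h^0=1$ and $h^1=g$ on the special fibre. There it is a sum of line bundles $\mathcal O(-a_i)$ with $0\le a_i\le g+1$.

Put $R_N=R\cap H^0(X,N(u)_\infty)$. For $N\ge g$, the quotient $R_N/\pi'R_N$ is the full space of sections of the $N$-th twist on the special fibre. The required data therefore follow by linear algebra from the lattices $R_N$ with $N\le2g+2$.

An element $f\in H^0(X,N(u)_\infty)$ lies in $R$ exactly when the coefficients of its characteristic polynomial over $K'(u)$ lie in $\mathcal O_{K'}[u]$. These coefficients are polynomials of degree at most $N\deg u$. Choose $N'>N\deg u$ prime to $p$. By interpolation, $f\in R$ exactly when $v(f(Q))\ge0$ for all $Q$ with $u(Q)^{N'}=1$. These are polynomially many lattice conditions. ∎

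Let $A$ be the set of roots of $\Theta$. By Proposition 11, all jumps of points of $A$ have polynomially bounded denominators. The same holds for the numbers $v(a-a')$ with $a\ne a'$ in $A$. By resultant bounds and Lemma 7, all these numbers lie in a polynomially bounded interval.

List all rationals satisfying these two bounds, and insert the midpoint of each consecutive pair. Call the resulting list $r_1<r_2<\cdots$, and put $S=\{\zeta(a,r_i):a\in A,\ i\geq1\}$.

By Lemma 6, $x^{-1}(S)$ is the vertex set of a skeleton $\Gamma$ of polynomial size. Because of the midpoints, $\Gamma$ has no loops or multiple edges.

**Sample points.** Fix a polynomially bounded integer $N_1>\deg\Theta+2\gamma$ prime to $p$. Consider triples $\omega=(i,a,Q)$ with $a\in A$ and $Q\in X(\overline K)$ such that $\beta=x(Q)-a$ satisfies
$$\beta^{qN_1}=\pi^{jN_1},\qquad\text{where }r_i=j/q.$$
They form a finite $K_0$-scheme of polynomial size. Let $\Omega$ be the $G_K$-stable subset of triples with $D(x(Q),r_i)\cap A=\emptyset$.

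For $\omega\in\Omega$, the component of $x^{-1}D(x(Q),r_i)$ containing $Q$ is a disc. Its boundary is a vertex $\xi(\omega)$ of $\Gamma$. Every vertex arises in this way, since the values of $\beta$ occupy $N_1$ different residue classes.

We can list the $G_K$-orbits on $\Omega\times\Omega$ by decomposing $\mathfrak p$ in the corresponding number fields. For each pair $(\omega,\omega')$, work over $K(\omega,\omega')$. Over this field both vertices are Galois-fixed and $X$ has a rational point.

**Equality of vertices.** Suppose that $i'=i$ and $v(a-a')\ge r_i$. Apply Lemma 13 to $u_\omega=(x-a)/\beta$. By (F3), each of $Q,Q'$ specializes to a point on exactly one irreducible component. These components agree exactly when $\xi(\omega)=\xi(\omega')$.

The local degree $n_{\xi(\omega)}$ is the dimension of the corresponding local factor of $(R/\pi'R)\otimes k'(u_\omega)$.

**Edges.** Suppose that $i'=i+1$ and $v(a-a')\ge r_i$. Apply Lemma 13 to
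$$u=\frac{x-a'}{\beta}+\frac{\beta'}{x-a'}.$$
In the $x$-line, the preimage of the Gauss point under $u$ is $\{\zeta(a',r_i),\zeta(a',r_{i+1})\}$. The preimage of the residue disc of $0$ is the open annulus between these points.

By (F3), the two vertices are adjacent exactly when the components marked by $Q$ and $Q'$ meet above $\bar u=0$. The integral closures for $u_\omega$ and $1/u_{\omega'}$ are contained in the one for $u$. These inclusions locate the node as a place on each component.

The edge has length $(r_{i+1}-r_i)/n_\xi$, where $\xi$ is its endpoint over a midpoint radius.

**Residue curves.** Put $K'=K(\omega)$ and $\xi=\xi(\omega)$. We have computed the residue field $\kappa_\omega$ of $v_\xi$ on $K'(X)$. By valuation theory, $k(C_\xi)$ is a normal extension of $k\kappa_\omega$, and its automorphism group is the image of the inertia group of $K'$.

This image lies in $\operatorname{Aut}(k(C_\xi)/k(\bar u_\omega))$ and fixes the direction of $Q$. That automorphism group has order at most $d$. By Riemann–Hurwitz, fewer than $2\gamma$ points of $C_\xi$ have a nontrivial stabilizer in it.

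By the choice of $N_1$, every vertex therefore has a sample point $\omega$ for which inertia acts trivially. Call such a point *good*. We recognize the good sample points of a vertex as those maximizing the separable degree of $\kappa_\omega/k'(\bar u_\omega)$.

For a good $\omega$, the extension $k(C_\xi)/k\kappa_\omega$ is purely inseparable, of the known degree
$$p^b=n_\xi/[\kappa_\omega:k'(\bar u_\omega)].$$
Thus $k(C_\xi)=(k\kappa_\omega)^{1/p^b}$. We obtain $C_\xi$, with its nodes, by applying the inverse of the $p^b$-power Frobenius to all coefficients.

## 8. Assembly without a splitting field

We now know every equality and incidence, one Galois orbit of pairs at a time. To write down the graph, we must label the elements of $\Omega$ consistently, although their splitting field may be too large to construct.

We do this by passing to characteristic $p$, following Krasner and Deligne, and then using the canonical extensions of Harbater, Katz and Gabber.

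**Proposition 14.** *Given finite extensions $L_i/\mathbb Q_p$ and homomorphisms between them, one can compute in polynomial time an explicit diagram of finite sets isomorphic to the diagram $\big(\operatorname{Hom}(L_i,\overline{\mathbb Q}_p)\big)_i$.*

*Proof.* Normalize $v(p)=1$, and let $N$ bound the degrees of the $L_i$. Extending the base field does not change the diagram of geometric points.

*Step 1: making discriminants small.* We find a totally ramified extension $K_1/\mathbb Q_p$, of polynomial degree $e_1$, over which every field factor of every $L_i\otimes K_1$ has discriminant of valuation less than $1/10$.

If $p>N$, all factors are tame, and $K_1=\mathbb Q_p(p^{1/(10N)})$ works.

Suppose that $p\le N$. The different of $L_i$ has valuation $\delta<1+\lfloor\log_pN\rfloor$. If $L_i$ is ramified, its largest upper ramification break is $\delta+\max v(\varpi-\varpi')-1$. Here $\varpi'\neq\varpi$ runs over the conjugates of a uniformizer over the maximal unramified subfield [De, Appendix]. This break is at most $2\delta-1$, so it is less than $w=2\lfloor\log_pN\rfloor+1$.

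For $K_1=\mathbb Q_p(\zeta_{p^j})$, the Herbrand function at $w$ is at most $p^w-1$. Hence each factor of $L_i\otimes K_1$ has different of valuation at most $p^w/e_1\le N^3/e_1$. It suffices to take $e_1>10N^4$.

*Step 2: passing to characteristic $p$.* Write the ring of integers of each factor as $\mathcal O_{K_1}[T]/(f)$. The homomorphisms are then given by integral polynomials.

Tilting [Sc, §3] gives an algebraically closed valued field $C^\flat$ containing $F=\mathbb F_p((t))$ and an isomorphism $\mathcal O_{C^\flat}/t^{e_1}\cong\mathcal O_{\mathbb C_p}/p$. We choose $t$ to correspond to a uniformizer of $K_1$. Lift all our polynomials modulo $p$ to $\mathbb F_p[t][T]$.

The discriminants have valuation less than $1/10$. By Hensel's lemma, the roots of $f$ correspond bijectively to those of its lift, with corresponding roots agreeing to valuation at least $9/10$. Hensel's lemma also corrects each lifted homomorphism to a true one, inducing the same map on roots.

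We obtain an isomorphic diagram over $F$, with polynomially bounded discriminant exponents.

*Step 3: a tame base change.* Let $L/F$ be one of its fields. We claim that there is a tame Galois extension $F'=\mathbb F_q((s))$, with $s^a=t$ and of polynomial degree, such that each factor of $L\otimes F'$ is a tower of totally ramified Artin–Schreier extensions of $F'$.

In the Galois closure of $L/F$, let $P$ be the wild inertia group and let $G_L$ be the subgroup fixing $L$. Choose a characteristic central series $(P_j)$ of $P$ with elementary abelian quotients. The vector space
$$\bigoplus_jP_j(G_L\cap P)/P_{j+1}(G_L\cap P)$$
has at most $N$ elements, so each of its linear automorphisms has order at most $N$.

The group $G_L$ acts on this space through its tame quotient. Hence the action is killed by a tame extension $L_1/L$ whose ramification index and residue degree are at most $N$. Choose $F'$ to contain the maximal tame subextension of $L_1/F$. Over $F'$, the groups $P_jG_{LF'}$ form a subnormal chain with elementary abelian quotients, which proves the claim.

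We find $F'$ and the towers by trying the polynomially many pairs $(q,a)$ and computing automorphisms of order $p$.

*Step 4: canonical extension.* Base change is an equivalence from finite étale $\mathbb F_q[s^{-1}]$-algebras with $p$-group monodromy to finite étale $F'$-algebras with $p$-group monodromy [Ka]. Indeed, both maximal pro-$p$ fundamental groups are free, and Artin–Schreier theory identifies their $H^1$.

Let $\mathcal B\subset L\otimes F'$ be the algebra given by this equivalence. Define the étale $\mathbb F_p$-algebra
$$\Phi(L)=(\mathcal B/s^{-1}\mathcal B)^{\operatorname{Gal}(\mathbb F_q/\mathbb F_p)}.$$
It is canonically independent of $F'$. It is functorial, since for each homomorphism we can use a common $F'$ for its source and target. Any two geometric fibre functors on $\operatorname{Spec}\mathbb F_q[s^{-1}]$ are isomorphic. So $\Phi$ preserves the diagram of geometric points.

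We compute $\mathcal B$ along each tower $F'=F_0\subset F_1\subset\cdots$. Nontrivial steps occur only when $p\le N$. Suppose that $\mathcal B_j\subset F_j$ is known. It is the ring of functions regular away from one rational point of a curve. By Riemann–Hurwitz, the genus $g_j$ of this curve is polynomially bounded.

Write $F_{j+1}=F_j(y)$ with $y^p-y=b$, where $b$ has polynomially bounded pole order. By the equivalence, there is $y_0\in F_j$ with $b-(y_0^p-y_0)\in\mathcal B_j$. By Riemann–Roch, we may change $y_0$ by an element of $\mathcal B_j$ so that its pole order is at most $2g_j$.

Modulo the maximal ideal of the valuation ring of $F_j$, finding $y_0$ is an $\mathbb F_p$-linear problem of polynomial size. Hensel's lemma supplies the remaining terms. Then $\mathcal B_{j+1}=\mathcal B_j[y-y_0]$.

At each step, reduce the $\mathbb F_q[s^{-1}]$-basis so that its pole orders are at most $2g_j+N$. There are at most $\log_2N$ steps, each losing polynomially much $s$-adic precision. So $\Phi$ is computable on objects and on homomorphisms.

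*Step 5: finite fields.* For each prime $\ell\le N$, construct a tower of fields $\mathbb F_{p^{\ell^j}}$ with $\ell^j\le N$. Their tensor products give compatible models of all $\mathbb F_{p^f}$ with $f\le N$. List the embeddings of each field factor of the diagram into its model, and evaluate the homomorphisms. This produces the explicit diagram. ∎

## 9. Proof of Theorem 1

**Skeleton and stable curve.** Apply Proposition 14 to the diagram of the fields $K$, $K(\omega)$ and $K(\omega,\omega')$, with the maps coming from the two projections. Take the fibre over one embedding of $K$. This labels $\Omega$ and tells us the orbit of every labelled pair.

Include in the diagram the unramified fields of prime-power degree up to the largest degree present, with all their embeddings. Choosing compatible labels for these fields places all residue fields in one $\overline{\mathbb F}_p$.

Section 7 now gives $\Gamma$ with its edge lengths, its map to the tree, its residue curves and their nodes. Contract the unstable rational components, adding lengths along chains. This proves parts 1 and 2.

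**Conductor and $L$-factor.** By [DDM, Corollary 1.6],
$$H^1(X_{\overline K},\mathbb Q_\ell)\cong H^1(\Gamma)\otimes\mathrm{Sp}_2\ \oplus\ \bigoplus_{\xi\bmod G_K}\operatorname{Ind}_{G_{K_\xi}}^{G_K}H^1(C_\xi,\mathbb Q_\ell),$$
where $K_\xi$ is the stabilizer field of $\xi$.

Fix a good $\omega$ for $\xi$, and put $K'=K(\omega)$. Take a generator of $K'/K$, and form the polynomial whose roots are its values at the conjugates $\omega'$ of $\omega$ with $\xi(\omega')=\xi$. This is a product of known irreducible factors over $K'$, and its coefficients generate $K_\xi$.

The edges of $\Gamma$ are oriented equivariantly by radius. Each has the same stabilizer as its endpoint over a midpoint radius. So $H^1(\Gamma)$ is the virtual permutation representation
$$\mathbb Q[\text{edges}]-\mathbb Q[\text{vertices}]+\mathbf 1.$$
Its contribution is determined by the discriminants and residue degrees of the fields $K_\xi$.

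By the induction formulas, it remains to treat $H^1(C_\xi)$ over $K_\xi$. For $K_\xi\subset K''\subset K'$, let $\kappa(K'')$ be the residue field of $v_\xi$ on $K''(X)$. Geometrically, and up to a purely inseparable extension, it is the function field of the quotient of $C_\xi$ by the inertia group of $K''$.

The $L$-factor is therefore given by the numerator of the zeta function of $\kappa(K_\xi)$. Since the inertia group of $K'$ acts trivially, the conductor is
$$\int_{-1}^\infty\big(2g_\xi-2\,\mathrm{genus}\,\kappa(K'_t)\big)\,dt.$$
Here $K'_t$ is the subfield of $K'$ fixed by the upper ramification group $G_{K_\xi}^t$. These subfields and their breaks are obtained by factoring the ramification polynomial of $K'/K_\xi$ according to its Newton polygon.

It suffices to compute each $\kappa(K'')$ up to a purely inseparable extension, since such extensions preserve the genus and the zeta function. Write $v_\xi(\Theta)=j/q$, and put $u=\Theta^q/\pi^j\in K_0[x]$. Its reduction at $\xi$ is nonconstant.

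Let $R$ be the ring of Lemma 13 for $u_\omega$. Choose $f\in R$ whose reduction generates $\kappa(K')$ over $\mathbb F_p(\bar u)$. Such an element exists because every finite extension of $\mathbb F_p(\bar u)$ is simple.

The group $G_{K''}$ preserves the disc $D[a,r_i]$. So the characteristic polynomial of $f$ over $K''(X)$ has coefficients in $R$, and we can compute its reduction at $\xi$. Since $\xi$ is fixed, its valuation extends uniquely from $K''(X)$ to $K'(X)$. The reduction is therefore a power of the minimal polynomial of $\bar f$ over $\kappa(K'')$.

Let $\kappa_1\subset\kappa(K'')$ be generated by $\bar u$ and the reduced coefficients. Counting distinct roots gives
$$[\kappa(K'):\kappa_1]_{\rm sep}\le[\kappa(K'):\kappa(K'')]_{\rm sep}.$$
Hence $\kappa(K'')/\kappa_1$ is purely inseparable. Computing the genera of these fields $\kappa_1$ proves part 3.

Finally, the Lauder–Wan algorithm [LW] computes the zeta function of a plane curve over $\mathbb F_q$ deterministically, in time polynomial in $p$, $\log q$ and the degree. Apply it to plane models of the fields $\kappa_1$, and correct for the places at singular points and at infinity. This gives the local $L$-factor. ∎

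## References

- [Am] O. Amini, *Equidistribution of Weierstrass points on curves over non-Archimedean fields*, arXiv:1412.0926.
- [AB] O. Amini, M. Baker, *Linear series on metrized complexes of algebraic curves*, Math. Ann. 362 (2015).
- [ABBR] O. Amini, M. Baker, E. Brugallé, J. Rabinoff, *Lifting harmonic morphisms I*, Res. Math. Sci. 2 (2015).
- [BPR] M. Baker, S. Payne, J. Rabinoff, *On the structure of non-Archimedean analytic curves*, Contemp. Math. 605 (2013).
- [BL] S. Bosch, W. Lütkebohmert, *Stable reduction and uniformization of abelian varieties I*, Math. Ann. 270 (1985).
- [BW] I. Bouw, S. Wewers, *Computing L-functions and semistable reduction of superelliptic curves*, arXiv:1211.4459.
- [BH] M. Brandt, P. A. Helminck, *Tropical superelliptic curves*, arXiv:1709.05761.
- [BuL] J. Buchmann, H. W. Lenstra, *Approximating rings of integers of number fields*, J. Théor. Nombres Bordeaux 6 (1994).
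- [CG] D. Cantor, D. Gordon, *Factoring polynomials over p-adic fields*, ANTS IV (2000).
- [CR] T. Chinburg, R. Rumely, *The capacity pairing*, J. Reine Angew. Math. 434 (1993).
- [Ch] A. Chistov, *Efficient factoring polynomials over local fields and its applications*, Proc. ICM Kyoto (1990).
- [CTT] A. Cohen, M. Temkin, D. Trushin, *Morphisms of Berkovich curves and the different function*, Adv. Math. 303 (2016).
- [De] P. Deligne, *Les corps locaux de caractéristique p, limites de corps locaux de caractéristique 0*, in *Représentations des groupes réductifs sur un corps local*, Hermann (1984).
- [DD] T. Dokchitser, C. Doris, *3-torsion and conductor of genus 2 curves*, Math. Comp. 88 (2019).
- [DDM] T. Dokchitser, V. Dokchitser, A. Morgan, *Tate module and bad reduction*, arXiv:1809.10208.
- [DDMM] T. Dokchitser, V. Dokchitser, C. Maistret, A. Morgan, *Arithmetic of hyperelliptic curves over local fields*, arXiv:1808.02936.
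- [GP] T. Gehrunger, R. Pink, *Reduction of hyperelliptic curves in residue characteristic 2*, arXiv:2404.14214.
- [He] P. A. Helminck, *A generalization of the Newton–Puiseux algorithm for coverings of semistable models*, arXiv:2007.09449.
- [Hs] F. Hess, *Computing Riemann–Roch spaces in algebraic function fields and related topics*, J. Symbolic Comput. 33 (2002).
- [HI] M.-D. Huang, D. Ierardi, *Efficient algorithms for the Riemann–Roch problem and for addition in the Jacobian of a curve*, J. Symbolic Comput. 18 (1994).
- [IRS] G. Ivanyos, L. Rónyai, Á. Szántó, *Decomposition of algebras over $\mathbb F_q(X_1,\dots,X_m)$*, Appl. Algebra Engrg. Comm. Comput. 5 (1994).
- [Ka] N. Katz, *Local-to-global extensions of representations of fundamental groups*, Ann. Inst. Fourier 36 (1986).
- [KRZ] E. Katz, J. Rabinoff, D. Zureick-Brown, *Uniform bounds for the number of rational points on curves of small Mordell–Weil rank*, Duke Math. J. 165 (2016).
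- [LW] A. Lauder, D. Wan, *Counting points on varieties over finite fields of small characteristic*, MSRI Publ. 44 (2008).
- [LM] C. Lehr, M. Matignon, *Wild monodromy and automorphisms of curves*, Duke Math. J. 135 (2006).
- [Le] A. K. Lenstra, *Factoring polynomials over algebraic number fields*, EUROCAL (1983).
- [LL] Q. Liu, D. Lorenzini, *Models of curves and finite covers*, Compositio Math. 118 (1999).
- [Os] O. Ossen, *Semistable reduction of covers of degree p*, arXiv:2404.16105.
- [Ra] M. Raynaud, *Spécialisation du foncteur de Picard*, Publ. Math. IHÉS 38 (1970).
- [Sc] P. Scholze, *Perfectoid spaces*, Publ. Math. IHÉS 116 (2012).
- [SSW] M. Schwegele, K. Stern, S. Wewers, *Semistable reduction of smooth quartics*, arXiv:2606.13863.
- [Sp] H. Spencer, *Wild conductor exponents of curves*, arXiv:2409.12688; *Simply branched covers of curves and wild conductor exponents*, arXiv:2607.24454.
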